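\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\Tr{{\rm Tr}\,}
\def\Arg{{\rm Arg}\,}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\I{{\cal I}}
\def\J{{\cal J}}
\def\one{{\bf 1}}
\def\av#1{\langle #1\rangle}

\begin{document}
\title{Maximal Fluctuation for the Number of Eigenvalues of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Fyodorov--Hiary--Keating asymptotics, up to a tight error, for the
eigenvalue counting function of a random $d$-regular graph of any fixed degree
$d\geq3$. On every interval inside the spectrum, its largest deviation from the
Kesten--McKay law is $\frac{\sqrt2}{\pi}(\log n-\frac34\log\log n)+O(1)$. The result
is derived from a general theorem which compares exponential moments of the counting
function with those of a logarithmically correlated Gaussian field. As another
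corollary we obtain two-sided estimates of Fisher--Hartwig type for all real exponents.
\end{abstract}

\section{Introduction and Formulation of Results}

The number of eigenvalues of a random matrix in an interval has Gaussian fluctuations
of logarithmic variance. This was proved by Costin and Lebowitz ([CL]) for the sine
field, and by Soshnikov ([So]) for the Airy and Bessel fields and the classical compact
groups. Part of the interest of these theorems lies in the conjecture that counting
functions of chaotic quantum systems behave in the same way ([ABS]).

The covariances found in [So] are those of a logarithmically correlated field. The
maximum of such a field measures exactly how rigid the spectrum is. Fyodorov, Hiary
and Keating ([FHK]) predicted, for characteristic polynomials and for the Riemann zeta
function, that these maxima have the form $\log n-\frac34\log\log n+O(1)$. For circular
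ensembles the first term was obtained in [ABB], the second in [PZ1], tightness in [CMN]
and convergence in law in [PZ2]. For the zeta function see [ABR]. The first term for the
counting function is also known for unitarily invariant hermitian ensembles ([CFLW]),
and for Wigner matrices and $\beta$-ensembles ([BLZ]).

We study this question for random regular graphs, a standard model of quantum chaos
([JMRR]) which has no determinantal structure. Fix $d\geq3$ and put $q=d-1$. Let $A$ be
the adjacency matrix of a uniformly chosen simple $d$-regular graph on $n$ vertices
($nd$ even), with eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. Their limiting density
is the Kesten--McKay density
$$\rho(E)=\frac{d\sqrt{4q-E^2}}{2\pi(d^2-E^2)},\qquad |E|<2\sqrt q .$$
We define
\begin{equation}
S(E)=\pi\Bigl(\#\{k:\lambda_k>E\}-n\int_E^{2\sqrt q}\rho(x)\,dx\Bigr).
\end{equation}
Huang, McKenzie and Yau proved that $S=O(n^{o(1)})$ with high probability ([HMY1]), and
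established universality at the edge ([HMY2]). Universality of the local statistics in
the bulk was recently proved in [OA] and [HHW], and mesoscopic statistics are studied in
[Le]. To our knowledge, not even the first term of the maximum of $S$ was known.

Throughout the paper $\I\subset(-2\sqrt q,2\sqrt q)$ is a compact interval of positive
length, and
$$a_n=\sqrt2\,\Bigl(\log n-\frac34\log\log n\Bigr).$$

\noindent{\bf Theorem 1}
{\it The sequences $\sup_{\I}S-a_n$ and $\sup_{\I}(-S)-a_n$ are tight. Moreover, for
all $x\geq0$,
$$\P\bigl(\sup\nolimits_{\I}|S|>a_n+x\bigr)\leq C(1+x)e^{-\sqrt2x},\qquad C=C(d,\I).$$}

Define the classical locations $\gamma_k$ by $n\int_{\gamma_k}^{2\sqrt q}\rho=k$.
\medskip

\noindent{\bf Corollary}
{\it For either sign, the sequence
$\max_{k:\gamma_k\in\I}\{\pm\pi n\rho(\gamma_k)(\lambda_k-\gamma_k)\}-a_n$ is tight.}
\medskip

The next theorem shows that the Gaussian description is accurate up to a constant factor
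in the regime of large deviations. The energies may merge at any rate.
\medskip

\noindent{\bf Theorem 2}
{\it For any $r$ and $L$ there is $C=C(d,\I,r,L)$ such that for all $E_1,\dots,E_r\in\I$
and $s_1,\dots,s_r\in[-L,L]$
$$\Bigl|\log\E\exp\Bigl(\sum_k s_kS(E_k)\Bigr)-\frac12\sum_{k,l}s_ks_l
\log\min\Bigl(n,\frac1{|E_k-E_l|}\Bigr)\Bigr|\leq C.$$}

\noindent{\it Remark 1}.
By the Ihara--Bass formula, $-S$ is the argument of the Ihara zeta function of the graph
on its critical circle. Theorem 1 thus determines the extreme values of this argument.
We do not treat the modulus, the spectral edges, or convergence in law of the maximum.
\medskip

\noindent{\it Remark 2}.
The proof uses no local law. We create the edges one at a time, and attach an infinite
tree to each half-edge that is still free. Conservation of flux then bounds the Green
function between free half-edges at {\it real} energies, and $S$ becomes nearly a
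martingale. Tree boundary conditions are used in [BHY], and scattering matrices of graphs
in [KS]. The martingale is analogous to those of [Ki] and [BHNY] for circular ensembles.
We also use the differential equation method ([Wo]), Lindeberg's replacement, and
Bramson's barrier method ([Br]) in a form close to [Ro].
\medskip

The general comparison theorem is stated in \S2 and reduced there to one estimate,
Proposition 1, which is proved in \S3. Theorem 1 is proved in \S4. Theorem 2 and the
Corollary are proved in \S5.

\section{The Comparison Theorem for the Pairing Process}

Give each vertex $d$ half-edges and put $M=nd$. At {\it stage} $m=M,M-2,\dots,2$ there
are $m$ free half-edges. We choose an ordered pair $I=(i,j)$ of distinct free half-edges
uniformly and join them. We write $\av{\cdot}$ for the average over this choice, $J$ for
the set of the other free half-edges, and a superscript $+$ for quantities at stage $m-2$.
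Conditioned on being simple, the final multigraph is our random graph. Until \S5 we work
without this conditioning.

Let $A_m$ be the adjacency matrix at stage $m$, a loop counting twice. Let $B$ be the
$n\times m$ matrix whose $a$th column is the indicator of the vertex carrying the free
half-edge $a$. Let $\Pi$ be the orthogonal projection onto the constant vector $\one$.
For $E\in\I$ write
$$E=2\sqrt q\cos\varphi=u^{-1}+qu,\qquad u=q^{-1/2}e^{-{\rm i}\varphi},\quad 0<\varphi<\pi,$$
and define
\begin{equation}
F_m=E-A_m-(E-d)\Pi-uBB^T,\quad g=B^TF_m^{-1}B,\quad X=(1-u^2)g-u .
\end{equation}
We have $\Im F_m=|\Im u|BB^T\geq0$. Hence $\ker F_m\subset\ker B^T$, and on the latter
space $1-\Pi$ is positive definite. So for each $n$ only finitely many energies make
some $F_m$, or $E-A$, singular. We exclude them. This is harmless, since $S$ is
right-continuous and all our bounds are uniform in $E$.

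Subscripts $I,J$ denote blocks. Put $\sigma=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$,
\begin{equation}\label{T}
\Delta=(1-X_{ij})^2-X_{ii}X_{jj},\quad
T=(\sigma-X_I)^{-1}=\frac1\Delta\begin{pmatrix}X_{jj}&1-X_{ij}\\1-X_{ij}&X_{ii}\end{pmatrix}.
\end{equation}
Primes refer to a second energy $E'\in\I$, and
$$Y=X'^*,\quad \alpha=\frac{1-u\bar u'}{u-\bar u'},\quad \Omega=1-YX+\alpha(X-Y),\quad
\ell=M|E-E'| .$$

\noindent{\bf Lemma 1}
{\it The matrix $X$ is symmetric, and at stage $M$ it equals
$u(B^TB-1)+(1-qu)\one\one^T/M$. At every stage, and for every choice of pairs,
\begin{gather}
X\one=\one,\qquad \|X\|\leq C,\qquad \sum\nolimits_a|X_{ai}|^2=1+O(|X_{ii}|),\label{ward}\\
X^+=X_J+X_{JI}TX_{IJ},\qquad \det F^+=\frac{\Delta}{1-u^2}\det F,\label{step}\\
\Omega^+=P'^*\Omega P,\qquad \|\Omega\|_{HS}^2\leq C(|\Tr\Omega|+\ell).\label{omega}
\end{gather}
Here $P$ is the $m\times(m-2)$ matrix with blocks $P_{J}=1$ and $P_{IJ}=TX_{IJ}$.}
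\medskip

\noindent{\it Proof}. The initial value follows from
$F_M=(u^{-1}-u)(1-\Pi)+d(1-u)\Pi$. Since $A_m\one=d\one-B\one$, we have
$F\one=(1-u)B\one$, which gives $X\one=\one$. Next,
$$F^+=F-B_I(\sigma-u)B_I^T,\qquad(\sigma-u)^{-1}-g_I=(\sigma-X_I)/(1-u^2).$$
The Woodbury formula gives $(F^+)^{-1}B^+=F^{-1}BP$ and (\ref{step}). The resolvent
identity reads
$$g'^*-g+(u-\bar u')g'^*g=(E-E')(F'^{-1}B)^*(1-\Pi)F^{-1}B .$$
Multiplying its left side by $(1-u^2)(1-\bar u'^2)/(\bar u'-u)$ we get $\Omega$. This
proves $\Omega^+=P'^*\Omega P$. For $E'=E$ we obtain the conservation of flux:
\begin{equation}\label{flux}
-\Im g=|\Im u|\,g^*g,\qquad X^*X=1+\alpha_0(X-X^*),\qquad\alpha_0=\frac{1-|u|^2}{u-\bar u}.
\end{equation}
This implies the rest of (\ref{ward}). Finally, $\alpha_0$ and $\alpha_0'$ are imaginary
and within $C|E-E'|$ of $\alpha$. So (\ref{flux}) gives
$\|X^*-Y\|^2_{HS}=2\Re\Tr\Omega+O(\ell)$ and
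$\Omega=(X^*-Y)(X+\alpha)+(\alpha-\alpha_0)(X-X^*)$. \qed
\medskip

For an invertible matrix $F$ with $\Im F\geq0$, let $\Theta(F)$ be the sum of the
arguments of its eigenvalues, taken in $[0,\pi]$. It is continuous in $F$, and
\begin{equation}\label{rank}
|\Theta(F)-\Theta(\widetilde F)|\leq\pi\,{\rm rank}(F-\widetilde F).
\end{equation}
Indeed, for $\epsilon>0$ the polynomial $s\mapsto\det(F+{\rm i}\epsilon+s(\widetilde F-F))$
has degree at most this rank and has no zeros in $[0,1]$. We define
$$z_m=\Theta(F_{m-2})-\Theta(F_m)+\Arg(1-u^2)\quad(m\geq4),\qquad Z_m=\sum_{k>m}z_k .$$
Sums over stages always run over even integers. Call the pair $(i,j)$ {\it regular} if
$|X_{ij}|\leq\frac18$ and $|X_{ii}X_{jj}|\leq\frac18$. In this case $|\Delta-1|<\frac12$.
\medskip

\noindent{\bf Lemma 2}
{\it We have $S(E)=Z_2(E)+O(1)$, $|z_m|\leq3\pi$, and
\begin{equation}\label{z}
z_m=-\Im(2X_{ij}+X_{ij}^2+X_{ii}X_{jj})
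+O\bigl(|X_{ij}|^3+|X_{ij}X_{ii}X_{jj}|+|X_{ii}X_{jj}|^2\bigr).
\end{equation}}

\noindent{\it Proof}. By (\ref{rank}), $|z_m|\leq3\pi$ and
$\Theta(F_2)=\pi\#\{\lambda_k>E\}+O(1)$. Also
$\Theta(F_M)=n(\varphi+\Arg(1-u^2))+O(1)$. The first claim now follows from
$$\varphi-\frac{d-2}2\Arg(1-u^2)=\pi\int_E^{2\sqrt q}\rho .$$
Here both sides vanish at $\varphi=0$ and have $\varphi$-derivative
$2dq\sin^2\varphi/(d^2-E^2)$.

For an irregular pair (\ref{z}) is trivial. For a regular pair it suffices to show that
$z_m=\Arg\Delta$. Consider the convex set of $2\times2$ matrices $G$ with
$-\Im G\geq|\Im u|G^*G$. It contains $G_0=u/(1-u^2)$ and, by (\ref{flux}), $g_I$. On
this set $\det(1-s(\sigma-u)G)\neq0$ for $0\leq s<1$. Indeed, $v=s(\sigma-u)Gv$ gives
$$s|\Im u||Gv|^2=\Im(v^*G^*v)\geq|\Im u||Gv|^2,$$
so $v=0$. The change of the argument of this determinant over $0\leq s\leq1$ is
$\Theta(F^+)-\Theta(F)$ for $G=g_I$. For $G=G_0$ the determinant is
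$(1-(1-s)^2u^2)/(1-u^2)$, and the change is $-\Arg(1-u^2)$. On the segment between these
two matrices, $X_I$ is multiplied by a number in $[0,1]$. So the value at $s=1$ is
always $\Delta/(1-u^2)$ with $|\Delta-1|<\frac12$, and the claim follows by continuity. \qed
\medskip

Fix distinct energies $E_1,\dots,E_r\in\I$, put $\ell_{kl}=M|E_k-E_l|$, and regard $z_m$
and $Z_m$ as vectors in ${\mathbb R}^r$. Let $\widetilde z_m$ be independent centered
Gaussian vectors whose covariance matrices satisfy
\begin{equation}\label{V}
\Bigl|V_m(k,l)-\frac2m1_{\{m>\ell_{kl}\}}\Bigr|\leq
\frac Lm\Bigl(\frac1m+\min\Bigl(\frac m{\ell_{kl}},\frac{\ell_{kl}}m\Bigr)\Bigr).
\end{equation}
Put $\widetilde Z_m=\sum_{k>m}\widetilde z_k$.
\medskip

\noindent{\bf Theorem 3}
{\it Let $f$ be a real $C^3$ function of the whole path $Z=(Z_m)$. Suppose that its
derivatives of orders $1,2,3$ are bounded by $L$ as multilinear forms with respect to
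the supremum norm.

a) We have $C^{-1}\leq\E e^{f(Z)}/\E e^{f(\widetilde Z)}\leq C$ with $C=C(d,\I,r,L)$.

b) Suppose that $f$ depends only on the increments $z_m$ with $m''<m\leq m'$. Then the
ratio tends to $1$, uniformly in all other data, as $m''$, $M/m'$ and
$\min_{k\neq l}\ell_{kl}/m'$ tend to infinity.}
\medskip

The main difficulty is that joining two half-edges with large diagonal entries of $X$
can create new large entries. We shall avoid such pairs. Given $\theta\in(0,\frac18)$,
call a pair {\it forbidden} if $|X_{ii}X_{jj}|>\theta$ at one of the $r$ energies. Let
$\beta_m$ be the fraction of forbidden pairs, so that
$$\beta_m\leq2p_m,\qquad p_m=\frac1\theta\sum_{E}\Bigl(\frac1m\sum_a|X_{aa}|\Bigr)^2 .$$
Here $\sum_E$ runs over the $r$ energies. Given an even number $m_*$, let $\tau$ be the
first (that is, the largest) stage with $p_m>\frac14$ or $m\leq m_*$. We may assume that
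$M$ is large compared with $m_*$. The error of one Gaussian replacement and the total
error are
\begin{gather*}
\varepsilon_m=|\av{z_m}|+\|\av{z_mz_m^T}-V_m\|+\av{|z_m|^3}+\beta_m+m^{-3/2},\\
{\cal E}=\tau+\sum_{m>\tau}\varepsilon_m .
\end{gather*}
By (\ref{ward}), $\av{X_{ij}}$ and $\av{|X_{ij}|^2}$ are $O(1/m)$. Thus (\ref{z}) gives
\begin{equation}\label{crude}
\varepsilon_m+\av{|z_m|^2}\leq C\bigl(m^{-1}+\min(1,p_m)\bigr),
\end{equation}
with $C$ independent of $\theta$.

A random sequence of pairs is called {\it $K$-controlled} if, at each stage $m>\tau$, the
conditional law of the next pair has a density $Q_{ij}$ with respect to $\av\cdot$ which
vanishes on forbidden pairs and satisfies
\begin{equation}\label{Q}
Q_{ij}\leq K,\qquad\av{(Q_{ij}-1)^2}\leq K(m^{-1}+p_m).
\end{equation}

\noindent{\bf Proposition 1}
{\it Given $d,\I,r,L,K$, one can choose $\theta$, $m_*$ and $C$ so that every
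$K$-controlled sequence satisfies $\E e^{K{\cal E}}\leq C$. Moreover, there is a random
stage $\tau_1\geq\tau$ with $\P(\tau_1=m)\leq C\exp(-m^{0.01}/C)$ such that for
$m>\tau_1$
\begin{equation}\label{fineerr}
\beta_m\leq\frac C{m^{3/2}},\quad
\varepsilon_m\leq\frac Cm\Bigl(\sqrt{\frac mM}+m^{-1/8}
+\sum_{k\neq l}\min\Bigl(\frac m{\ell_{kl}},\frac{\ell_{kl}}m\Bigr)\Bigr).
\end{equation}}

\noindent{\it Proof of Theorem 3}. Construct an auxiliary sequence of pairs as follows.
At a stage $m>\tau$ draw $(i,j)$ uniformly. If it is forbidden, reject it and use instead
a uniform allowed pair $(i',j')$. From stage $\tau$ on reject nothing. Let $N$ be the
number of rejections.

To couple this sequence with the pairing process, keep a permutation $\varpi$ of the
half-edges, initially the identity. The pairing process joins $\varpi(i)$ and
$\varpi(j)$. After a rejection replace $\varpi$ by $\varpi\circ\varsigma$, where
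$\varsigma$ permutes $\{i,j,i',j'\}$ and sends $(i',j')$ to $(i,j)$. Then $\varpi$ always
maps the auxiliary pairs onto the true ones, each true pair is conditionally uniform, and
$\varpi$ moves at most $4N$ points. By (\ref{rank}) the two paths $Z$ differ by $O(N)$ in
the supremum norm. So $\E e^{f(Z)}$ lies between the two numbers
$\E_{\rm aux}e^{f(Z)\pm C_0N}$. Fix the sign.

Let $H_m$ be the mean of $e^f$ when the auxiliary path is continued from stage $m$ by the
Gaussian increments. Let $H(z)$ be the same mean with the first of these increments set
equal to $z$. Thus $H_m=\E H(\widetilde z_m)$ and $H_{m-2}=H(z_m)$. The derivatives of $H$
of orders up to three are bounded by $CH$, and so $H(z)=H(0)e^{O(|z|)}$. Let $\iota_m$ be
the indicator of a rejection. Taylor's formula gives
$$\E_{\rm aux}\bigl(H_{m-2}\,e^{\pm C_0\iota_m}\mid\text{past}\bigr)=H_m\,e^{O(\varepsilon_m)},
\qquad m>\tau .$$
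Also $e^{f(Z)}=H_\tau e^{O(\tau)}$. Reweight each step $m>\tau$ by
$H_{m-2}e^{\pm C_0\iota_m}$ divided by its conditional mean, and let $\E_Q$ be the
expectation for the resulting law. Since $H_M=\E e^{f(\widetilde Z)}$,
\begin{equation}\label{lind}
\E_{\rm aux}e^{f(Z)\pm C_0N}=\E e^{f(\widetilde Z)}\cdot\E_Q\,e^{O({\cal E})}.
\end{equation}
Given the past, $\iota_m$ is independent of the pair finally used. Hence $Q_{ij}$ is
proportional to $H(z_m)$ on the allowed pairs. As $\beta_m\leq\frac12$, we get
$Q_{ij}\leq C$ and $\av{(Q_{ij}-1)^2}\leq C(\av{|z_m|^2}+\beta_m)$. None of these
constants depends on $\theta$ or $m_*$. So by (\ref{crude}) we can fix $K$ first and then
apply Proposition 1. Together with Jensen's inequality for the lower bound, this proves a).

For b) we stop at stage $\max(\tau,m'')$. For $m>m'$ the function $H$ is constant, and the
error of the step is $O(\beta_m)$. The final error $O(\tau)$ is absent if $\tau\leq m''$.
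Thus the exponent in (\ref{lind}) is still $O({\cal E})$, and by (\ref{fineerr}) it tends
to zero uniformly on the event $\{\tau_1\leq m''\}$. The probability of this event tends
to one. Taking $K$ twice as large, we conclude by the Schwarz inequality. \qed

\section{Proof of Proposition 1}

In this section $\P$ is the law of a $K$-controlled sequence, and $\E_m$ is the
conditional expectation at stage $m$. Constants $c,C$ do not depend on $\theta$, whereas
$c_\theta,C_\theta$ may. The number $m_*$ is chosen last. We put
$$D=\sum_E\sum_a|X_{aa}|^2,\qquad h^2=\frac{1+D}m+p_m .$$
We constantly use $\av{|N_{ij}|^2}\leq2\|N\|^2_{HS}/m^2$. In particular,
$\av{|N_{ij}|^2}\leq C/m$ if $\|N\|\leq C$, and $\av{\|X_I\|^2}\leq Ch^2$. By Lemma 1,
$X^+$ (extended by zeros) differs from $X$ by a matrix of bounded rank and bounded norm,
hence of bounded trace norm.

We first follow some averages of the entries of $X$. Let $w_a=(X^2)_{aa}$,
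$y_a=\sum_b|X_{ab}|^4$, and
$$y=\frac1m\sum_ay_a,\quad W=\frac1m\sum_a|w_a|^2,\quad w=\frac1m\Tr XX',\quad
\kappa=\frac1m\Tr XY .$$
Statements about them refer to all choices of $E,E'$ among the $r$ energies, including
$E'=E$ in $w$.
\medskip

\noindent{\bf Lemma 3}
{\it There are $s_0,C_1>0$ with the following property. Let $(s_k)$ be a nonincreasing
positive sequence with $s_m\leq s_0$. Outside an event of probability
$C\sum_{k\geq m}\exp(-cks_k^2)$, if $m\geq\tau$ and $h\leq s_k$ at all stages $k>m$, then
at stage $m$
$$y+W+|w|\leq C_1(m/M+s_m).$$
Conditionally on a stage $m_0\geq m$ at which $|\Im\kappa|\geq c_1$, the same is true of
the bound $|\kappa|\leq C(m/m_0+s_m)$, with all constants depending on $c_1$.}
\medskip

\noindent{\it Proof}. The functions $my,mW,mw,m\kappa$ are Lipschitz for the trace norm
on bounded sets of matrices. (For $my$, use that entrywise products of bounded matrices
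are bounded.) So their increments are bounded. With an error $O(h)$ in the mean increment,
we may replace $\E_m$ by $\av\cdot$ and $X^+$ by
$$\widehat X_{ab}=X_{ab}+X_{ai}X_{jb}+X_{aj}X_{ib},\qquad a,b\in J,$$
since the trace norm of $X^+-\widehat X$ is $O(\|X_I\|)$. We write $\approx$ for equality
up to terms whose moduli have average $O(h)$. Such are $\|X_I\|$ and the $(i,j)$ entries
of bounded matrices.

For $N=XX'$ or $N=XY$, expanding the product gives
$$\Tr N^+-\Tr N\approx-2N_{ii}-2N_{jj}+2N_{ii}N_{jj}.$$
Similarly $(my)^+-my\approx-2y_i-2y_j+2y_iy_j$. To check this, consider the mixed terms in
$\sum|\widehat X_{ab}|^4$. Those linear in $\widehat X-X$, such as
$\sum|X_{ab}|^2\bar X_{ab}X_{ai}X_{jb}$, are $(i,j)$ entries of bounded matrices up to
$O(\|X_I\|)$. By the Schwarz inequality the others are bounded by multiples of the square
roots of
$$\sum_{a,b}|X_{ab}X_{ai}X_{jb}|^2\qquad\text{and}\qquad\sum_a|X_{ai}X_{aj}|^2,$$
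and both sums have average $O(1/m)$. Hence each of $x=y,w,\kappa$ satisfies
$$|x^+-x|\leq\frac Cm,\qquad\E_m(x^+-x)=-\frac2m\,x(1-x)+O\Bigl(\frac hm\Bigr).$$
The solution of the corresponding differential equation with value $x_0$ at $m_0$ is
$$\hat x_m=\frac{(m/m_0)\,x_0}{1-(1-m/m_0)\,x_0}.$$
It is $O(m/m_0)$ when $x_0$ is bounded and separated from $[1,\infty)$. This holds for
$\kappa$ by assumption. It holds for $y$ and $w$ with $m_0=M$, because up to $O(1/M)$
their initial values are $1/q$ and $e^{-{\rm i}(\varphi+\varphi')}$.

For $\delta_k=x_k-\hat x_k$ we have
$$\delta_{k-2}=\Bigl(1-\frac2k(1-2\hat x_k)\Bigr)\delta_k
+O\Bigl(\frac{|\delta_k|^2+h}k\Bigr)+\xi_k,$$
where the $\xi_k=O(1/k)$ are martingale differences. The product of the factors between
stages $k$ and $m$ is $O(m/k)$. By Azuma's inequality the total contribution of the
$\xi_k$ to $\delta_m$ exceeds $s_m$ with probability at most $4\exp(-cms_m^2)$. Exclude
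these events at all stages $\geq m$. If $s_0$ is small, induction gives
$|\delta_m|\leq Cs_m$.

Finally, up to a vector of $\ell^1$ norm $O(\|X_I\|+|(X^2)_{ij}|)$,
$$w_a^+-w_a=X_{ai}^2(w_j-1)+X_{aj}^2(w_i-1)+2X_{ai}(X^2)_{aj}+2X_{aj}(X^2)_{ai}.$$
The squared $\ell^2$ norm of the right side has average $O(y+1/m)$. Its last two terms,
summed against $\bar w_a$, give $(i,j)$ entries of bounded matrices. Therefore, with
$E'=E$ in $w$,
$$\E_m(W^+-W)=-\frac4m(1-\Re w)W+O\Bigl(\frac{y+h}m\Bigr).$$
We replace $w$ by $\hat w+O(s_k)$ and repeat the previous argument. The products are now
$O(m^2/k^2)$ and the source is $O(1/M+s_k/k)$. This gives the bound on $W$. \qed
\medskip

We turn to the diagonal of $X$. By (\ref{ward}), the $\ell^1$ norm of the diagonal is
almost conserved by the leading terms of (\ref{step}), whichever allowed pair is chosen.
We use a smooth version of this norm. Let $\zeta_a=X_{aa}/\theta$, let $\hat\zeta_a$ be its
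radial projection onto the closed disc of radius $2$, and put
$$\psi(\zeta)=\sqrt{1+|\zeta|^2}-1,\qquad\Psi=\sum_E\sum_a\psi(\zeta_a),\qquad
\Phi=\sum_E\sum_a|\hat\zeta_a|^2 .$$
One checks that
\begin{equation}\label{psi}
\psi(\zeta)\geq|\zeta|-|\hat\zeta|+\tfrac14|\hat\zeta|^2 .
\end{equation}
Since $|\zeta_a|\leq C/\theta$, we have
\begin{equation}\label{compare}
c\theta\Psi\leq\Phi\leq4\Psi,\quad D\leq C\min\bigl(\Phi,\theta(m+\Psi)\bigr),\quad
p_m\leq2\theta\Bigl(\frac\Phi m+\frac{\Psi^2}{m^2}\Bigr).
\end{equation}

\noindent{\bf Lemma 4}
{\it For allowed pairs $\Psi^+-\Psi\leq\Gamma_{ij}+\nu_{ij}$, where $|\Gamma_{ij}|\leq C$,
$0\leq\nu_{ij}\leq C_\theta$, and
\begin{gather*}
\av{\Gamma_{ij}}\leq\Bigl(-\frac12+C\max_E\sqrt{y+W}\Bigr)\frac\Phi m+Cp_m+\frac Cm,\\
\av{\Gamma_{ij}^2}\leq C\Bigl(\frac\Phi m+p_m\Bigr),\qquad
\av{\nu_{ij}}\leq C_\theta\frac{1+\sqrt\Phi}m .
\end{gather*}}

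\noindent{\it Proof}. It is enough to treat one energy. For a regular pair and $a\in J$,
formulas (\ref{T}) and (\ref{step}) give
\begin{multline*}
\zeta_a^+=\zeta_a+X_{ai}^2\zeta_j+X_{aj}^2\zeta_i+\frac2\theta X_{ai}X_{aj}\\
+O\Bigl(\frac{|X_{ij}|+|X_{ii}X_{jj}|}\theta\Bigr)(|X_{ai}|^2+|X_{aj}|^2).
\end{multline*}
Remove the error containing $X_{ii}X_{jj}$, and replace $\zeta_i,\zeta_j$ by
$\hat\zeta_i,\hat\zeta_j$. As $\psi$ is $1$-Lipschitz, (\ref{ward}) shows that this changes
$\sum_a\psi(\zeta_a^+)$ by at most
$$|\zeta_i|-|\hat\zeta_i|+|\zeta_j|-|\hat\zeta_j|+C|X_{ii}X_{jj}|/\theta .$$
We combine this, by (\ref{psi}), with the loss of $\psi(\zeta_i)+\psi(\zeta_j)$ from
$\Psi$. To the remaining increments we apply
$$\psi(\zeta_a+v)\leq\psi(\zeta_a)+\Re(\chi_av)+\tfrac12|v|^2,\qquad
\chi_a=\bar\zeta_a(1+|\zeta_a|^2)^{-1/2}.$$
Put $N=X\,{\rm diag}(\chi)X$ and $o_i=|\chi_i|+\sum_a|\chi_a||X_{ai}|^2$. We obtain the
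required inequality with
\begin{align*}
\Gamma_{ij}={}&-\tfrac14(|\hat\zeta_i|^2+|\hat\zeta_j|^2)+\Re(\hat\zeta_jN_{ii}+\hat\zeta_iN_{jj})\\
&+\tfrac32(y_i|\hat\zeta_j|^2+y_j|\hat\zeta_i|^2)+C\min(1,|X_{ii}X_{jj}|/\theta),\\
\nu_{ij}={}&C_\theta\Bigl(|N_{ij}|+|X_{ij}|(o_i+o_j)+|X_{ij}|^2+\sum_a|X_{ai}X_{aj}|^2\Bigr).
\end{align*}
The contributions of $a\in I$ to the entries of $N$ are absorbed by $\nu_{ij}$ and by the
last term of $\Gamma_{ij}$. An allowed pair that is not regular has $|X_{ij}|>\frac18$.
For it the inequality follows from $|\Psi^+-\Psi|\leq C/\theta$, after enlarging $C_\theta$.

Since $|\chi_a|\leq\min(1,|\hat\zeta_a|)$, we have $\|N\|\leq C$ and
$\|N\|_{HS}^2+\sum_io_i^2\leq C\Phi$. Also
$$|\Tr N|=\Bigl|\sum_a\chi_aw_a\Bigr|\leq\sqrt{\Phi mW},\qquad
\Bigl|\sum_a\hat\zeta_a\Bigr|\leq\sqrt{\Phi m}.$$
The bounds on the averages follow. \qed
\medskip

For small $s,\eta>0$ let $\tau_2$ be the first stage at which $m\leq m_*$ or one of the
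inequalities
\begin{equation}\label{coarse}
\Psi\leq\eta m,\qquad y+W\leq C_1(m/M+s)
\end{equation}
fails. By (\ref{compare}), for $m>\tau_2$ we have $h^2\leq C(\theta+1/m)$ and
$p_m\leq C(\theta+\eta)\Phi/m$. In particular $\tau_2\geq\tau$ when $\theta$ is small and
$m_*$ is large.
\medskip

\noindent{\bf Lemma 5}
{\it Given $K'$, there are $s,\eta,c>0$ such that for all small $\theta$, all
$m_*\geq m_*(\theta)$ and all $m>m_*$,
\begin{gather}
\E(e^{c\Psi_m};\,\tau_2\leq m)\leq C_\theta,\qquad\P(\tau_2=m)\leq C_\theta e^{-cm},\label{l5a}\\
\E\Bigl(\exp\Bigl(K'\sum_{\tau_2<k\leq m}p_k\Bigr);\,\tau_2\leq m\Bigr)\leq m^{C_\theta}.\label{l5b}
\end{gather}}

\noindent{\it Proof}. Let $m>\tau_2$ and $0<\mu\leq1$. We have
$e^{\mu(\Gamma+\nu)}\leq1+\mu\Gamma+C\mu^2\Gamma^2+C_\theta\nu$. By Lemma 4, and by
(\ref{Q}) with the Schwarz inequality for $\av{(Q-1)\Gamma}$,
\begin{multline*}
\E_me^{\mu(\Psi^+-\Psi)}\leq1+C_\theta\frac{1+\sqrt\Phi}m\\
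+\frac{\mu\Phi}m\Bigl(-\frac12+C_2\Bigl(\sqrt{m/M}+\sqrt s+\sqrt{\theta+\eta}+\mu\Bigr)\Bigr),
\end{multline*}
where $C_2\geq1$ is independent of $s,\eta,\theta$. Choose $s\leq s_0$ and $\mu_*$ with
$C_2(\sqrt s+\mu_*)\leq\frac18$, and put
$$\mu_m=\mu_*\exp\bigl(4C_2(\sqrt{m/M}-1)\bigr)\geq\mu_0 .$$
Then $(\mu_m-\mu_{m-2})\Psi\geq C_2\mu_{m-2}\Phi/\sqrt{mM}$, which compensates the term
$\sqrt{m/M}$. Next choose $\eta$ so that, for $\theta\leq\eta$, we have
$C_2\sqrt{\theta+\eta}\leq\frac18$ and $K'p_m\leq\mu_0\Phi/(16m)$. Finally use
$C_\theta\sqrt\Phi\leq\mu_0\Phi/16+C'_\theta$. For $U_m=e^{\mu_m\Psi_m}$ we obtain
\begin{equation}\label{lyap}
\E_mU_{m-2}\leq U_m\exp\Bigl(-K'p_m-\frac{\mu_0\Phi}{8m}+\frac{C_\theta}m\Bigr),\qquad m>\tau_2 .
\end{equation}
As $\Phi\geq c\theta\Psi$, the right side is at most $(1-1/m)U_m+C'_\theta/m$. Since
$U_M\leq C_\theta$, induction gives $\E(U_m;\tau_2\leq m)\leq C_\theta$. This proves the
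first bound. The second follows from Markov's inequality and Lemma 3 with $s_k=s$.
Iterating (\ref{lyap}) from stage $m$ to stage $\tau_2$ gives (\ref{l5b}). \qed
\medskip

It is essential that $c$ in (\ref{l5a}) does not depend on $\theta$. We now define
$\tau_1$. For $E\neq E'$ put $\Lambda=\Tr\Omega$, so that
\begin{equation}\label{kappa}
m\kappa=m-\Lambda+\alpha\Tr(X-Y),\qquad\Lambda_M=M(1-e^{-{\rm i}(\varphi-\varphi')})+O(1).
\end{equation}
Thus $|\Lambda_M|\leq C(\ell+1)$ and $|\Im\Lambda_M|\geq2c_0\ell-C$ for some $c_0>0$. Let
$m_\ell$ be the minimum of $M$ and the least even integer $\geq A_1\ell$. Here $A_1$, and
then $A_2$ below, are large constants depending on $\theta$. Let $\tau_1$ be the first
stage at which $m\leq m_*$ or one of the following fails:
\begin{gather}
\Psi\leq m^{0.01},\qquad y+W+|w|\leq C_1(m/M+m^{-1/4}),\label{f1}\\
|\Tr X|\leq m^{0.02},\label{f2}\\
|\Lambda-\Lambda_M|\leq c_0\ell+m^{1/4}\quad\text{if }m\geq m_\ell,\label{f3}\\
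|\kappa|\leq A_2(m/m_\ell+m^{-1/4})\quad\text{if }m<m_\ell .\label{f4}
\end{gather}
For large $m_*$ these conditions imply (\ref{coarse}), so $\tau_1\geq\tau_2$. They also give
$D\leq Cm^{0.01}$ and $h^2\leq C_\theta m^{-0.99}$.
\medskip

\noindent{\bf Lemma 6}
{\it For $m>m_*$ we have $\P(\tau_1=m)\leq C_\theta\exp(-c_\theta m^{0.01})$.}
\medskip

\noindent{\it Proof}. In this proof all constants may depend on $\theta$, and martingales
are stopped at $\tau_1$. We use Freedman's inequality ([Fr]): if a martingale has bounded
increments whose conditional variances add up to at most $v$, then it deviates by $x$ with
probability at most $4\exp(-cx^2/(v+x))$. Condition (\ref{f1}) is covered by (\ref{l5a})
and by Lemma 3 with $s_k=k^{-1/4}$.

For (\ref{f2}), formulas (\ref{T}) and (\ref{step}) give
\begin{multline*}
\Tr X^+-\Tr X=X_{ii}(w_j-1)+X_{jj}(w_i-1)+2(X^2)_{ij}\\+O(\|X_I\|^2+|(X^2)_{ij}|^2).
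\end{multline*}
Since $X^2\one=\one$, we have $\av{(X^2)_{ij}}=O(1/m)$. By (\ref{Q}) the increment
therefore has conditional mean $-\frac2m(1-w)\Tr X+O(h^2)$ and conditional second moment
$O(h^2)$. By (\ref{f1}) and (\ref{f2}), at a stage $k>\tau_1$ this mean is
$-\frac2k\Tr X+O(|\Tr X|/M+k^{-0.99})$. Hence $t_k=\Tr X/k$ changes by
$O(|t_k|/M+k^{-1.99})$ plus a martingale difference of size $O(1/k)$ and variance
$O(k^{-2.99})$. By Freedman's inequality, outside probability $C\exp(-cm^{0.01})$ the
martingale part is at most $k^{-0.985}$ at every stage $k\geq m$. Gronwall's lemma then
gives $|t_m|\leq Cm^{-0.985}$, which implies (\ref{f2}).

We come to (\ref{f3}). Let $R=X_{I\cdot}-\sigma1_{I\cdot}$, a $2\times m$ matrix. Extended
by two zero columns, $P$ equals $1+1_{\cdot I}TR$. Insert this into (\ref{omega}), and use
$XY=1+\alpha(X-Y)-\Omega^T$. With $\widetilde T=(\sigma-Y_I)^{-1}$ we find
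\begin{align*}
\Lambda^+-\Lambda&=\Tr T(X\Omega)_I+\Tr\widetilde T(\Omega Y)_I+\Tr G\Omega_I
-\Tr\widetilde T\Omega_IT\Omega_I^T,\\
G&=-T\sigma-\sigma\widetilde T+T\bigl(2+\alpha(X_I-Y_I)-X_I\sigma-\sigma Y_I\bigr)\widetilde T .
\end{align*}
If $X_I=Y_I=0$, then $T=\widetilde T=\sigma$ and $G=0$. If only the vector
$v_j=(X_{ij},Y_{ij},X_{jj},Y_{jj})$ vanishes, we still have
$T_{ij}=\widetilde T_{ij}=1$ and $T_{ii}=\widetilde T_{ii}=G_{ii}=0$.

Let $\omega_i$ be the sum of the moduli of the $(i,i)$ entries of $\Omega$, $X\Omega$ and
$\Omega Y$. Let $\omega_{ij}$ be the same sum for the $(i,j)$ and $(j,i)$ entries. For pairs
regular at both energies, Taylor's formula shows that $\Lambda^+-\Lambda$ is the sum of
\begin{equation}\label{main}
(X\Omega+\Omega Y)_{ij}+(X\Omega+\Omega Y)_{ji}+b_i\cdot v_j+b_j\cdot v_i-2\Omega_{ii}\Omega_{jj}
\end{equation}
and a remainder bounded by a constant times
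$$\omega_{ij}(|v_i|+|v_j|+\omega_i+\omega_j+\omega_{ij})
+\omega_i|v_j|^2+\omega_j|v_i|^2+\omega_i\omega_j|v_j| .$$
Here the vector $b_i=O(\omega_i)$ does not depend on $j$. For the other pairs the remainder
is $O(1)$, and their fraction is $O((y+y')/m+D^2/m^2)$.

Put $\hat\ell=\ell+m^{1/4}$. By (\ref{omega}) and (\ref{f3}),
$|\Lambda|+\|\Omega\|^2_{HS}\leq C\hat\ell$. Thus $\av{\omega_i^2}\leq C\hat\ell/m$ and
$\av{\omega_{ij}^2}\leq C\hat\ell/m^2$. For fixed $i$, the mean of $|v_j|^2$ over $j$ is
$O(h^2)$, and the mean of $v_j$ is $O(m^{-0.98})$ by (\ref{ward}) and (\ref{f2}). The matrix
$N=X\Omega+\Omega Y$ annihilates $\one$, so $\av{N_{ij}}=-\Tr N/(m(m-1))$. It follows that
(\ref{main}) has average $O(\hat\ell^2m^{-2}+\hat\ell m^{-1.4})$ and mean square
$O(\hat\ell^2m^{-2}+\hat\ell h^2/m)$. The modulus of the remainder has average
$O(\hat\ell m^{-1.4}+(y+y')/m)$. By (\ref{Q}),
$$|\E_m(\Lambda^+-\Lambda)|+\E_m|\Lambda^+-\Lambda|^2\leq
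C\Bigl(\frac{\hat\ell^2}{m^2}+\frac{\hat\ell}{m^{1.4}}+\frac1M+m^{-5/4}\Bigr).$$
The sum of the right side over the stages before $m$ is at most
$C(\ell^2/m+\ell m^{-0.4}+1)$. For $m_\ell\leq m<M$ this is less than
$\frac12(c_0\ell+m^{1/4})$, provided $A_1$ and $m_*$ are large. By Freedman's inequality,
(\ref{f3}) is the cause of $\tau_1=m$ with probability at most $4\exp(-cm^{1/4})$.

Finally, suppose that $m_\ell>\tau_1$. Then (\ref{kappa}), (\ref{f2}) and (\ref{f3}) give
$|\Im\kappa|\geq c_0/(2A_1)$ at stage $m_\ell$, if $m_*$ is large. So (\ref{f4}) is covered
by Lemma 3. \qed
\medskip

We can now prove (\ref{fineerr}). Let $m>\tau_1$. Then
$\beta_m\leq C_\theta D^2/m^2$ and $\av{|X_{ij}|^3}\leq C\sqrt y/m$. Moreover
$\Im\av{X_{ij}}$ and $\av{X_{ii}X_{jj}}$ are $O(m^{-1.9})$, and
\begin{align*}
\av{X_{ij}X'_{ij}}&=\frac wm+O(m^{-1.9}),\\
4\av{\Im X_{ij}\,\Im X'_{ij}}&=\frac2m\Re(\kappa-w)+O(m^{-1.9}).
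\end{align*}
For $m\geq m_\ell$ we have $|\kappa-1|\leq C(\ell+m^{1/4})/m$ by (\ref{kappa}). This also
holds for $E'=E$, when $\Lambda=0$. For $m<m_\ell$ we have (\ref{f4}). Inserting these bounds
into (\ref{z}) and using (\ref{V}), we obtain (\ref{fineerr}).

It remains to bound ${\cal E}={\cal E}_1+{\cal E}_2+{\cal E}_3$. Here ${\cal E}_1$ comes
from the stages $m>\tau_1$, ${\cal E}_2$ from $\tau_2<m\leq\tau_1$, and ${\cal E}_3$ is the
rest, including $\tau$. By (\ref{fineerr}), ${\cal E}_1\leq C_\theta$. Choose $K'$ to be a
large multiple of $K$. By (\ref{crude}), (\ref{l5b}) and the Schwarz inequality,
$$\E e^{2K{\cal E}_2}\leq1+\sum_{m>m_*}m^{C_\theta}\P(\tau_1=m)^{1/2},$$
which is bounded by Lemma 6.

For ${\cal E}_3$, condition on the past at $\tau_2=m$ and put
$\Sigma=m+\sum_{\tau<k\leq m}\nu_k$, where $\nu_k$ is the value of $\nu_{ij}$ at stage $k$.
By Lemma 4 and (\ref{Q}), the conditional mean of $e^{\Sigma-m}$ is at most
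$\exp(C_\theta\sqrt m)$. For large $m_*$ we have $\Psi_m\leq\eta(m+2)+C/\theta\leq m$. Since
$|\Gamma_{ij}|\leq C$, it follows that $\Psi_k\leq C\Sigma$ for $\tau\leq k\leq m$. By
(\ref{compare}), $p_k\leq C\theta\Sigma^2/k^2$ at these stages. Consequently
$\tau\leq m_*+C\sqrt\theta\,\Sigma$, and (\ref{crude}) gives
$${\cal E}_3\leq m_*+C\log m+C\sqrt\theta\,\Sigma .$$
For small $\theta$ the conditional mean of $e^{2K{\cal E}_3}$ is therefore at most
$$e^{2Km_*}m^C\exp\bigl(C\sqrt\theta\,m+C_\theta\sqrt m\bigr).$$
Choose $\theta$ so that $C\sqrt\theta<c/2$, with $c$ from (\ref{l5a}), and then choose
$m_*$. Summing over $m$ shows that $\E e^{2K{\cal E}_3}$ is bounded. Proposition 1 follows
by the Schwarz inequality. \qed

\section{Proof of Theorem 1}

The pairing is simple with probability bounded below (Lemma 7 in \S5), so it suffices to
treat the pairing process. We consider $S$. The proof for $-S$ is the same, because
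Theorem 3 is symmetric under a change of sign.

We need the classical ballot estimates (see [Ma], \S3, and [AS]). If $Y_j$ is a random walk
with standard Gaussian steps and $Y_0=0$, then for $a,b\geq0$
\begin{gather}
\P(Y_j\leq a+4\log(1+j),\ j\leq k)\leq\frac{C(1+a)}{(1+k)^{1/2}},\label{b1}\\
\P(a+Y_j\geq0,\ j\leq k;\ a+Y_k\in[b,b+1])\leq\frac{C(1+a)(1+b)}{(1+k)^{3/2}} .\label{b2}
\end{gather}
For $a=b=0$ the last probability is also at least $c(1+k)^{-3/2}$.

Let $t=\lfloor\log M\rfloor-1$. For $0\leq k\leq t$ let $m_k$ be the largest even integer
$\leq Me^{-k}$, and put $S_k=Z_{m_k}$. By Lemma 2, $|S-S_k|\leq Ce^{t-k}$. Take the variance
of $\widetilde z_m$ to be $2/m+O(m^{-2})$, adjusted so that
$\widetilde S_k=\widetilde Z_{m_k}$ is a standard Gaussian walk. For two energies let the
Gaussian increments coincide up to the level
$$k(E,E')=\min\bigl(t,\lfloor\log_+(1/|E-E'|)\rfloor\bigr)$$
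and be independent afterwards. Then (\ref{V}) holds. Every function $f$ below is a linear
form minus the logarithm of a sum of exponentials of affine forms. All these forms have
coefficients of bounded $\ell^1$ norm, so Theorem 3 applies with a fixed $L$. We put
$\gamma=3/(2\sqrt2)$, so that $a_n=\sqrt2\,t-\gamma\log t+O(1)$.
\medskip

\noindent{\it The upper bound}. Take nested partitions of a slightly larger interval than
$\I$, the partition of level $k$ consisting of $O(e^k)$ intervals of length at most
$e^{-k}$. For an interval $\J$ of level $k$, let $\bar S(\J)$ be the mean of $S_k$ over
$\J$. The counting function is monotone, so $S(E')\geq S(E)-Cn(E-E')$ for $E'<E$. Hence
$\sup_\I S\leq\max\bar S(\J)+C$, the maximum being over level $t$. Define the barrier
$$b_k=x+\sqrt2\,k+\gamma\log\frac{t-k+1}{t+1}.$$
Let $\J$ have level $k\geq1$ and ancestors $\J_0\supset\dots\supset\J_k=\J$. Let
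${\cal A}(\J)$ be the event that $\bar S(\J_j)\leq b_j$ for $j<k$ and $\bar S(\J)>b_k$.
Since $b_t=a_n+x+O(1)$, it suffices to prove
\begin{equation}\label{cross}
\P({\cal A}(\J))\leq C(1+x)e^{-\sqrt2x}e^{-k}\Bigl(\frac{t+1}{k(t-k+1)}\Bigr)^{3/2}
\end{equation}
and to sum over $\J$ and $k$.

Fix $E\in\J$ and write $S_j=S_j(E)$. Put $l_j=\log(1+\min(j,k-j))$ and
\begin{gather*}
\Xi=\max_{j\leq k}\bigl(|\bar S(\J_j)-S_j|-l_j\bigr)\geq0,\\
e^{-f}=1+e^{2(b_k-S_k)}+\sum_{j<k}e^{2(S_j-b_j-2l_j)} .
\end{gather*}
On ${\cal A}(\J)$ we have $e^{-f}\leq Ce^{2\Xi}$. So by Jensen's inequality
$$1_{{\cal A}(\J)}\leq C\sum_{j\leq k}e^{-2l_j}\sum_\pm\frac1{|\J_j|}
\int_{\J_j}e^{f\pm2(S_j(E')-S_j(E))}\,dE' .$$
For $E'\in\J_j$ we have $\widetilde S_j(E')=\widetilde S_j(E)$. Theorem 3a) therefore gives
$\P({\cal A}(\J))\leq C\,\E e^{f(\widetilde S)}\leq C\sum_{v\geq1}e^{-2v}P_v$, where
$$P_v=\P\bigl(\widetilde S_j\leq b_j+2l_j+v,\ j<k;\ \ \widetilde S_k\geq b_k-v\bigr).$$
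Change the measure so that $Y_j=\widetilde S_j-\sqrt2j$ is a standard walk. This introduces
the factor $e^{-\sqrt2Y_k-k}$. On the event in question $Y_k\geq b_k-\sqrt2k-v$, and for
$j<k$
$$Y_j\leq x+v+2\log(1+j),\qquad Y_j-Y_k\leq2v+4\log(1+k-j).$$
Apply (\ref{b1}) to the first $\lfloor k/3\rfloor$ steps and, in reversed time, to the last
$\lfloor k/3\rfloor$ steps. The sum of the other steps has density at most $Ck^{-1/2}$. Thus
$$P_v\leq C(1+x+v)(1+v)\,k^{-3/2}\exp\bigl(-k-\sqrt2(b_k-\sqrt2k-v)\bigr).$$
Summing over $v$ gives (\ref{cross}).
\medskip

\noindent{\it The lower bound}. Fix a large integer $R$. Put $T=t-2R$,
$\mu=\sqrt2-\gamma T^{-1}\log T$, and
$$Y_j=\mu j-(S_{R+j}-S_R),\qquad e^{-f}=e^{5Y_T}+\sum_{j=0}^Te^{-5Y_j},\qquad
{\cal W}=\int_\I e^f\,dE .$$
We first compute in the Gaussian model, with expectation $\widetilde\E$. After a change of
measure $Y$ is a standard walk, at the price of the factor $e^{\mu Y_T-\mu^2T/2}$. Note that
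$e^{-\mu^2j/2}$ is of order $e^{-j}T^{3j/(2T)}$ for $0\leq j\leq2T$.

For the standard walk, the event $\{\min_jY_j\geq0,\ Y_T\leq1\}$ has probability of order
$T^{-3/2}$. Apply (\ref{b2}) before and after each time $j$. This shows that the conditional
mean of $e^{-f}$ on this event is at most
$$C+C\,T^{3/2}\sum_j(1+j)^{-3/2}(1+T-j)^{-3/2}\leq C .$$
On the other hand $e^f\leq e^{-5v}$ with $v=\max(Y_T,-\min_jY_j)\geq0$. Using Jensen's
inequality for the first bound and (\ref{b2}) for the second, we get
\begin{equation}\label{first}
{\cal M}:=\widetilde\E e^f\geq ce^{-T},\qquad\widetilde\E e^{f+Y_T}\leq Ce^{-T}.
\end{equation}

Now let two walks $Y,Y'$ coincide up to time $j$ and have independent steps afterwards. The
change of measure gives the factor $\exp(\mu(Y_T+Y'_T-Y_j)-\mu^2(2T-j)/2)$. Sum (\ref{b2})
over the unit intervals containing $Y_j$. We see that, under the original Gaussian law, both
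walks stay above $-v$ and end below $v$ with probability at most
$$C(1+v)^5e^{3\sqrt2v}\,e^{j-2T}c_j,\qquad c_j=\frac{T^{3-3j/(2T)}}{(1+j)^{3/2}(1+T-j)^3}.$$
Since $3\sqrt2<5$, this gives $\widetilde\E e^{f+f'}\leq Ce^jc_j{\cal M}^2$. Moreover
$\sum_jc_j\leq C$, because $T^{(T-j)/T}\leq1+T-j$.

We return to the graph. Below, $o(1)$ refers to $R\to\infty$, uniformly in large $n$. By
Theorem 3b), $\E{\cal W}=(1+o(1))|\I|{\cal M}$. For the same reason, the pairs of energies
with $|E-E'|>e^{-R/2}$ contribute at most $(1+o(1))|\I|^2{\cal M}^2$ to $\E{\cal W}^2$. To the
other pairs we apply Theorem 3a). Among them, those whose walks $Y,Y'$ separate at time $j$
have measure $O(e^{-R/2-j})$. So their total contribution is $O(e^{-R/2}{\cal M}^2)$.

Given $\epsilon>0$, Chebyshev's inequality now lets us fix $R$ so that
${\cal W}\geq|\I|{\cal M}/2$ with probability at least $1-\epsilon$. The part of ${\cal W}$
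coming from energies with $Y_T>x$ or $S_R<-x$ has expectation at most
$$e^{-x}\int_\I\E\bigl(e^{f+Y_T}+e^{f-S_R}\bigr)dE\leq Ce^{R/2-x}{\cal M},$$
by Theorem 3a) and (\ref{first}). Take $x$ large. Then with probability at least
$1-2\epsilon$ some $E\in\I$ has $Y_T\leq x$ and $S_R\geq-x$. At this energy
$$S(E)\geq S_{t-R}(E)-Ce^R\geq\mu T-2x-Ce^R\geq a_n-C(\epsilon).$$
This completes the proof of Theorem 1. \qed

\section{Proof of Theorem 2 and of the Corollary}

In the pairing model we apply Theorem 3a) with $f=\sum_ks_kZ_2(E_k)$ and the positive
definite matrices $V_m(k,l)=\frac2m\exp(-\ell_{kl}/m)$. They satisfy (\ref{V}), and
$$\sum_mV_m(k,l)=\log\min(n,1/|E_k-E_l|)+O(1).$$
By Lemma 2 this proves Theorem 2 for the pairing model.

To pass to simple graphs we use the standard switching argument. A {\it switching} replaces
two pairs $\{i,j\},\{k,l\}$ by $\{i,k\},\{j,l\}$. It changes $A$ by a matrix of rank at most
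four, and hence changes $S$ by $O(1)$. Theorem 2 therefore follows from the next lemma. The
case $f=0$ of the lemma was used in \S4.
\medskip

\noindent{\bf Lemma 7}
{\it If a function $f$ of the pairing changes by at most $L$ under a switching, then for
large $n$ we have $\E e^f\leq C(d,L)\,\E(e^f;\ \text{the graph is simple})$.}
\medskip

\noindent{\it Proof}. Let $\Sigma_b$ be the sum of $e^f$ over the pairings from which exactly
$b$ edges have to be deleted to leave a simple graph. Let $b\geq1$. There are at least $b$
pairs $\{i,j\}$ which are loops or belong to multiple edges. For each of them there are at
least $cM$ pairs $\{k,l\}$ at distance at least two from it. Each such switching lowers $b$
by one or two. In the new pairing, $i$ and $j$ lie at equal or adjacent vertices, and they
determine the old pairing. So each pairing is obtained in at most $CM$ ways. Thus
$b\,\Sigma_b\leq C(\Sigma_{b-1}+\Sigma_{b-2})$, which gives $\sum_b\Sigma_b\leq C\Sigma_0$. \qed
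\medskip

To prove the Corollary, put $x_k=\pi n\int_{\gamma_k}^{\lambda_k}\rho$. Then
$S(\lambda_k)\leq x_k\leq S(\lambda_k-0)$. Conversely, $x_{k+1}-\pi\leq S(E)\leq x_k$ when
$\lambda_{k+1}\leq E<\lambda_k$. By Theorem 1 for a slightly larger interval, with
probability tending to one $\lambda_k-\gamma_k=O(n^{-1}\log n)$ for all $\gamma_k$ near
$\I$. Hence $x_k=\pi n\rho(\gamma_k)(\lambda_k-\gamma_k)+o(1)$. Up to $O(1)$, the maximum in
the Corollary lies between the suprema of $\pm S$ over a slightly smaller and a slightly
larger interval than $\I$. Theorem 1 applies to both. \qed

\end{document}
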